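\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Optimal Constant Dimension Codes and $q$-Steiner Systems\\ over All Finite Fields via Rank-Metric Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The constant dimension codes which meet the packing bound are the $q$-Steiner systems $S_q(t,k,n)$. Keevash, Sah, and Sawhney proved that they exist, subject to divisibility, when $n$ is large in terms of both $k$ and $q$. In this paper we remove the dependence on the field. For every $k$ there is an $n_0$ such that, for all $t<k$, all $n\ge n_0$, and all prime powers $q$, the divisibility conditions are sufficient. These conditions do not depend on $q$, so each such triple $(t,k,n)$ is realized over every finite field or over none. For arbitrary $n$ we show that the packing bound is attained up to a factor $1-q^{c-n}$, where $c$ depends only on $k$. This error term is best possible apart from the value of $c$. The construction is a multilevel one. A new family of maximum rank distance codes covers almost all the $t$-dimensional subspaces. The rest are covered with the help of negative codewords, which are then removed by exchanging cosets of lifted codes.
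\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{constant dimension code} is a set of $k$-dimensional subspaces of $\F_q^n$. The distance between two codewords $B$ and $B'$ is $2k-2\dim(B\cap B')$, and $\cA_q(n,2\delta,k)$ denotes the largest size of a code with minimum distance at least $2\delta$. Let $2\le\delta\le k$ and put $t=k-\delta+1$. The distance requirement says that no $t$-dimensional subspace lies in two codewords. This gives the \emph{packing bound}
\begin{equation}
\label{eq:packing}
\cA_q(n,2\delta,k)\le \gb{n}{t}\Big/\gb{k}{t},
\end{equation}
where $\gb{n}{t}$ is the Gaussian coefficient. A code which meets the bound is a \emph{$q$-Steiner system} $S_q(t,k,n)$. Counting the codewords through an $i$-dimensional subspace shows that it can exist only if
\begin{equation}
\label{eq:div}
\gb{k-i}{t-i}\ \text{ divides }\ \gb{n-i}{t-i}\qquad\text{for } 0\le i<t .
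\end{equation}

Koetter and Kschischang~\cite{KK} introduced these codes for error correction in random network coding. Their codes, of size $q^{t(n-k)}$, are liftings of maximum rank distance (MRD) codes~\cite{SKK}. Etzion and Silberstein~\cite{ES} enlarged them by a multilevel construction, and asked how far the resulting codes are from optimal. Blackburn and Etzion~\cite{BE} proved that~\eqref{eq:packing} is asymptotically tight when $q$ and $k$ are fixed and $n$ grows. The first $q$-Steiner system with $2\le t<k<n$, an $S_2(2,3,13)$, was found by Braun, Etzion, \"Osterg\aa rd, Vardy, and Wassermann~\cite{BEOVW}. Keevash, Sah, and Sawhney~\cite{KSS} then proved that~\eqref{eq:div} is sufficient for $n\ge n_0(q,k)$.

The dependence on $q$ is inherent in the random packing process used in~\cite{KSS}. The number of systems obtained there is about
\[
\left(\gb{n-t}{k-t}\Big/\exp\Big(\gb{k}{t}-1\Big)\right)^{\gb{n}{t}/\gb{k}{t}},
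\]
and for fixed $n$ the base of this expression tends to zero as $q$ grows. Thus random packing gives no reason to expect that a projective space of fixed dimension over a large field contains a $q$-Steiner system. Fazeli, Lovett, and Vardy~\cite{FLV} obtained designs with $n$ independent of $q$, but in their designs each $t$-dimensional subspace is covered a large number of times.

We prove that there are numbers $n_0$ and $c$, depending only on $k$, with the following properties.
\begin{itemize}
\item For every prime power $q$ and every $n\ge n_0$, an $S_q(t,k,n)$ exists if and only if~\eqref{eq:div} holds.
\item For every prime power $q$ and every $n\ge k$,
\[
\cA_q(n,2\delta,k)\ge (1-q^{c-n})\gb{n}{t}\Big/\gb{k}{t}.
\]
\end{itemize}
The proof does not use the existence theorem of~\cite{KSS}, and so it is also a new proof of that theorem. Its overall plan, in which an algebraic structure absorbs the negative blocks of a sparse signed design, is due to Keevash~\cite{Kee14} and was adapted to subspaces in~\cite{KSS}. Two ingredients are new. The first is an algebraic packing which is almost perfect over every field. The second is a random multilevel partition of the $t$-dimensional subspaces, which yields the sparse signed design directly.

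Section~\ref{sec:cells} introduces the notation, and the cells into which the $t$-dimensional subspaces will be partitioned. In Section~\ref{sec:labels} we construct the MRD codes which pack a cell. In Section~\ref{sec:multi} we describe the multilevel partition and a procedure which inserts a given subspace into the packing. In Section~\ref{sec:optimal} we remove the negative codewords and derive the two results above. Section~\ref{sec:conclude} lists some open problems.

\section{Lifted Codes, Cells, and Signed Decompositions}
\label{sec:cells}

In this section we fix the terminology and collect the known results that we need. Throughout, $1\le t<k$. A \emph{constant} is a number which is bounded in terms of $k$ alone. The letter $Q$ stands for a factor $q^c$ with a constant $c$, which may change from one occurrence to the next. Spaces, maps, and dimensions are over $\F_q$ unless another field is named.

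In any vector space, a $t$-dimensional subspace is called an \emph{edge} and a $k$-dimensional subspace is called a \emph{block}. We write $\partial B$ for the formal sum of the edges in a block $B$, and we identify a set of edges with the sum of its members. A \emph{packing} is a set of blocks no two of which share an edge, that is, a code with minimum distance at least $2\delta$. A \emph{signed decomposition} of a set $E$ of edges is a list of blocks with signs, repetitions allowed, such that $\sum\pm\partial B=E$. Its \emph{length} is the number of entries in the list. If all the signs are positive we call it a \emph{decomposition}. The blocks of a decomposition necessarily form a packing.

\subsection{Admissible dimensions}

Call $n\ge k$ \emph{admissible} if, for each $0\le i<t$, the number $k-i$ divides one of $n-t+1,\ldots,n-i$. This property depends only on the residue of $n$ modulo $l=k!$, and $k$ itself is admissible.

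\begin{lemma}
\label{lem:adm}
For every prime power $q$, the conditions~\eqref{eq:div} hold if and only if $n$ is admissible.
\end{lemma}
\begin{IEEEproof}
The $i$-th condition says that $\prod_{j=i}^{t-1}(q^{k-j}-1)$ divides $\prod_{j=i}^{t-1}(q^{n-j}-1)$. Suppose that $n$ is admissible. If the sequence $k-t+1,\ldots,k$ contains a multiple of $d$, then $n-t+1,\ldots,n$ contains one at least as early. Hence each initial segment of the second sequence has at least as many multiples of $d$ as the corresponding segment of the first. Factoring into cyclotomic polynomials gives~\eqref{eq:div}.

Conversely, assume~\eqref{eq:div} and let $d=k-i$. If $i=t-1$, then $q^d-1$ divides $q^{n-t+1}-1$, so $d$ divides $n-t+1$. Otherwise $d\ge3$. Unless $(q,d)=(2,6)$, Zsigmondy's theorem~\cite{Zs} gives a prime modulo which $q$ has order $d$. This prime divides some $q^{n-j}-1$ with $i\le j<t$, and then $d$ divides $n-j$. If $(q,d)=(2,6)$, let $e=\lceil (t-i)/2\rceil$. The first product is divisible by $3^{e+1}$. At most $e$ of the numbers $n-j$ are even, so $9$ divides some $2^{n-j}-1$, and then $6$ divides $n-j$.
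\end{IEEEproof}

\subsection{Lifted codes}

For a subspace $U\le A$ and a linear map $\psi$ from $U$ (or from $A$) to $W$, let
\[
[U;\psi]=\{(u,\psi(u)):u\in U\}\le A\oplus W .
\]
We call a subspace $\cC\le\Hom(A,W)$ an \emph{MRD code} if the restriction map $\cC\to\Hom(T,W)$ is bijective for every edge $T\le A$. Such codes exist whenever $\dim W\ge\dim A\ge t$: regard $W$ as a field containing $A$ and take the maps $x\mapsto\sum_{i<t}a_ix^{q^i}$~\cite{Del,Gab}. Direct sums of MRD codes on $A$ are MRD codes. For $\psi\in\Hom(A,W)$ we denote by $\Pi_T\psi$ the unique codeword which agrees with $\psi$ on $T$. The map $\Pi_T$ is linear.

From now on $L=\F_{q^l}$, $A=L^t$, and $K$ is a fixed $k$-dimensional subspace of $L$. Define
\[
\mu:K\to A,\qquad \mu(x)=(x,x^q,\ldots,x^{q^{t-1}}).
\]
By the Moore determinant, $\mu$ takes any $t$ independent elements to an $L$-basis of $A$. Equivalently,
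\[
\cP=\{\alpha\mu:\alpha\in\Hom_L(A,L)\}\le\Hom(K,L)
\]
is an MRD code. A map $K\to L^s$ is \emph{flat} if it lies in $\cP^s$. Its \emph{span} is the $L$-span of its image, which has $L$-dimension at most $t$. At most $Q$ flat maps have a given span.

Let $E_A$ be the set of edges of $A$ which span $A$ over $L$. For $g\in\GL_t(L)$ let $B_g=g\mu(K)$. This is a block, and all its edges are in $E_A$.

\subsection{Cells}

A \emph{cell} of \emph{rank} $j\le t$ is a pair $(Z,\pi)$, where $Z$ is a vector space and $\pi$ is an $\F_q$-linear map from $Z$ onto an $L$-space $X$ with $\dim_LX=j$. Its edge set $E(Z,\pi)$ consists of the edges $T\le Z$ such that $\pi(T)$ spans $X$ over $L$.

A cell can be \emph{refined} by any linear map $\sigma:Z\to L^s$ which maps $\ker\pi$ onto $L^s$. For each $L$-subspace $X'\le X\oplus L^s$ which has $L$-dimension at most $t$ and projects onto $X$, we form a \emph{child} $(Z',\pi')$. Here $Z'=(\pi,\sigma)^{-1}(X')$ and $\pi'$ is the restriction of $(\pi,\sigma)$. The edge sets of the children partition $E(Z,\pi)$, since an edge $T$ lies only in the child for which $X'$ is the $L$-span of $(\pi,\sigma)(T)$. The dimension of the kernel drops by $ls$.

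We use two published results. Ray-Chaudhuri and Singhi~\cite{RS} proved that~\eqref{eq:div} implies that the set of all edges of $\F_q^n$ has a signed decomposition. Kantor~\cite{Kan} proved that the inclusion matrix of edges against blocks in a space of dimension $k+t$ is invertible over the rationals.

\begin{lemma}
\label{lem:signed}
Let $r_0=k+(t+1)l$, and let $(Z,\pi)$ be a cell with $r=\dim\ker\pi\ge r_0$. There is a set $E'\subseteq E(Z,\pi)$ with $|E'|\le Q|Z|^{t-1}$ such that $E(Z,\pi)\setminus E'$ has a signed decomposition in $Z$ of length at most $Q|Z|^k$. If $r$ is admissible, or if the rank is $t$, we can take $E'=\emptyset$.
\end{lemma}
\begin{IEEEproof}
We first ignore the length. By M\"obius inversion, $E(Z,\pi)$ is an integer combination of the full edge sets of the spaces $\pi^{-1}(X')$, where $X'$ ranges over the $L$-subspaces of $X$. Their dimensions are congruent to $r$ modulo $l$. So if $r$ is admissible, Lemma~\ref{lem:adm} and~\cite{RS} give a signed decomposition.

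If the rank is $t$, write $Z=A\oplus W'\oplus W''$ with $\dim W''=k+l$. Then $\dim W'\ge\dim A$, so there is an MRD code in $\Hom(A,W')$. As $P$ ranges over this code, the edge sets of the cells $[A;P]\oplus W''$ partition $E(Z,\pi)$. The kernels of these cells have admissible dimension, and the first case applies.

In general, refine the cell so that the kernel has dimension at least $r_0$ and less than $r_0+l$. There are at most $|Z|^{t-1}$ children of rank less than $t$, each with at most $Q$ edges.Let $E'$ consist of these edges, and apply the second case to the other children.

To bound the length we use local decoding, as in~\cite{FLV,KSS}. Place an edge $T$ in a subspace of dimension $k+t$. By~\cite{Kan}, a unique rational combination $\Phi$ of its blocks has $\partial\Phi=T$. By symmetry the coefficient of $B$ depends only on $\dim(B\cap T)$. The coefficients therefore solve a nonsingular $(t+1)\times(t+1)$ integer system with entries at most $Q$. By Cramer's rule there is a positive integer $e\le Q$, independent of $T$, such that $eT$ is a signed sum of at most $Q$ terms $\partial B$. Now take any signed decomposition and reduce the net multiplicity of each block modulo $e$. At most $e|Z|^k$ entries remain. The error so created is a signed sum of at most $Q|Z|^k$ terms $eT$, and we correct these one at a time.
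\end{IEEEproof}

\section{Labelled Rank-Metric Codes}
\label{sec:labels}

In this section we decompose most of the edges of a cell of rank $t$. Every edge in $E_A$ lies in many blocks $B_g$. We lift these blocks so that blocks through the same edge receive different labels. This idea goes back to Wilson~\cite{Wil} and Blanchard~\cite{Bla}, who prescribe a label for each edge of a block separately. In our setting that would require a dimension which grows with $q$. We shall compute the labels by a formula of constant size instead.

Let $a=tl=\dim A$. A function $f$ from the edges of $A$ to $\F_q$ has \emph{width} at most $w$ if
\[
f(T)=\lambda(\Pi_T\psi)\qquad\text{for all } T,
\]
for some MRD code $\cC\le\Hom(A,W)$ with $\dim W\le w$, some linear form $\lambda$ on $\cC$, and some $\psi\in\Hom(A,W)$. The next lemma is the usual linearization of rational expressions (see~\cite{Cohn}), carried out with MRD codes.

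\begin{lemma}
\label{lem:width}
Constant functions have width at most $a$. If $f_1$ and $f_2$ have widths at most $w_1$ and $w_2$, then their product and their linear combinations have width at most $w_1+w_2$. If $f$ has width at most $w$ and is nowhere zero, then $1/f$ has width at most $w+2a$.
\end{lemma}
\begin{IEEEproof}
For constant functions take $\psi\in\cC$, and for linear combinations take direct sums. For the product, let $f_i$ be given by $(\cC_i,\lambda_i,\psi_i)$. Then
\[
\{(P_1,\,P_2-\lambda_1(P_1)\psi_2):P_1\in\cC_1,\ P_2\in\cC_2\}
\]
is an MRD code. The codeword which agrees with $(\psi_1,0)$ on $T$ has $P_1=\Pi_T\psi_1$ and $P_2=f_1(T)\Pi_T\psi_2$. Hence $\lambda_2(P_2)=f_1(T)f_2(T)$.

For the inverse, let $f-1$ be given by $(\cC,\lambda,\psi)$. The map $P\mapsto P+\lambda(P)\Pi_T\psi$ on $\cC$ has determinant $f(T)\ne0$. Therefore $\{P+\lambda(P)\psi:P\in\cC\}$ is an MRD code. The codeword which agrees with $\psi$ on $T$ satisfies $\lambda(P)f(T)=f(T)-1$, that is, $\lambda(P)=1-1/f(T)$.
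\end{IEEEproof}

We want to choose a basis in each edge using only these operations. The reduced row echelon form is not suitable, since its computation branches according to the positions of the pivots. Norm forms let us do Gaussian elimination without branching.

\begin{lemma}
\label{lem:frame}
One can choose a basis $s_1(T),\ldots,s_t(T)$ of each edge $T\le A$ so that all the coordinates of the vectors $s_i(T)$ are functions of constant width.
\end{lemma}
\begin{IEEEproof}
For $w\in\{a,a+1\}$ take an MRD code $\cC_w\le\Hom(A,\F_q^w)=(A^*)^w$. Let $\rho_w:A^w\to\cC_w^*$ be the transpose of the inclusion. It does not depend on $T$, and it is bijective on $T^w$ for every edge $T$. The inverse $J_{w,T}:\cC_w^*\to T^w\le A^w$ is the transpose of $\Pi_T$, so its matrix entries have width at most $w$.

Let $\operatorname{pr}:A^{a+1}\to A^a$ delete the last component, and put $G_T=\rho_a\circ\operatorname{pr}\circ J_{a+1,T}$. This is a $ta\times t(a+1)$ matrix of full row rank, and $J_{a+1,T}$ maps its kernel isomorphically onto $0\oplus T$. By Lemma~\ref{lem:width}, it suffices to compute a basis of $\ker G_T$ by a fixed sequence of a constant number of field operations, in which no divisor is ever zero.

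Suppose that column operations have made the first $i-1$ rows vanish to the right of the diagonal. Let $x=(x_0,\ldots,x_u)$ be the entries of row $i$ from column $i$ onward. Then $x\ne0$, because the rows are independent. For $d>u$ choose independent elements $1,\omega_1,\ldots,\omega_u$ of $\F_{q^d}$, and let $\nu_d(x)$ be the norm of $x_0+\sum_jx_j\omega_j$ over $\F_q$. This is a form of degree $d$ without nontrivial zeros over $\F_q$, and its coefficient of $x_0^d$ is $1$. Hence
\[
\nu_{u+2}(x)-x_0\nu_{u+1}(x)=\sum_{j=1}^ux_jp_j(x)
\]
for some forms $p_j$ of degree $u+1$. For each $j$, add $p_j(x)/\nu_{u+1}(x)$ times the column of $x_j$ to column $i$. The diagonal entry becomes $\nu_{u+2}(x)/\nu_{u+1}(x)\ne0$, and we use it to clear the entries to its right. The earlier rows do not change. After the last row, the last $t$ columns of the accumulated transformation form a basis of the kernel. The number of operations is bounded in terms of $a$ and $t$.
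\end{IEEEproof}

\begin{example}
For $t=1$ the lemma asks for a generator of each one-dimensional subspace $\langle x\rangle$. With norm forms in the $a$ coordinates of $x$, such a generator is $x\,\nu_a(x)/\nu_{a+1}(x)$.
\end{example}

\begin{theorem}
\label{thm:label}
There is a constant $w$ with the following property. For every space $W$ with $\dim W\ge w$, there are an MRD code $\cC\le\Hom(A,W)$ and a set $\cG\subseteq\cC$ with $|\cC\setminus\cG|\le|\cC|/q$ such that
\[
\{[T;P]:T\in E_A,\ P\in\cG\}
\]
has a decomposition into blocks of the form $[B_g;\psi]$, in which every $g\in\GL_t(L)$ occurs.
\end{theorem}
\begin{IEEEproof}
Take the direct sum of the codes which give the coordinates in Lemma~\ref{lem:frame}, with the sum of their linear forms. This form is nonzero. By scaling the components of $\psi$, this one code and form give every linear combination of the coordinates. Take $tk$ copies, and add a further MRD code as a direct summand to reach the dimension of $W$. We obtain an MRD code $\cC$ and a linear surjection $\lambda:\cC\to K^t$ with the following property: for every linear $\tau:A\to K$ there is a $\psi\in\Hom(A,W)$ such that
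\[
\lambda(\Pi_T\psi)=(\tau s_1(T),\ldots,\tau s_t(T))\qquad\text{for all }T .
\]
Call $\lambda(P)$ the \emph{label} of $P$. Let $\cG$ consist of the codewords whose label is a linearly independent $t$-tuple. The proportion of the other codewords is at most $\frac{q^t-1}{q-1}q^{-k}\le1/q$.

For each $g$, extend $(g\mu)^{-1}:B_g\to K$ to a linear map $\tau_g$ on $A$, and let $\psi_g$ correspond to $\tau_g$. We take the blocks
\[
[B_g;\psi_g+P],\qquad g\in\GL_t(L),\quad P\in\ker\lambda .
\]
Fix $T\in E_A$. If $T\le B_g$, the blocks which belong to $g$ cover, once each, exactly those edges $[T;P']$, $P'\in\cC$, for which $P'$ has the label $(\tau_gs_i(T))_i$. This label is independent. Conversely, for each independent $(x_1,\ldots,x_t)\in K^t$ there is exactly one $g$ with $g\mu(x_i)=s_i(T)$ for all $i$, since both the $\mu(x_i)$ and the $s_i(T)$ form $L$-bases of $A$. Thus every independent label occurs exactly once.
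\end{IEEEproof}

We call the codewords in $\cG$ \emph{good} and the others \emph{bad}. It is essential that $\cG$ does not depend on $T$. Because of this the uncovered edges again split into cells, one for each bad codeword, and the construction can be repeated. One more summand makes the decomposition flexible.

\begin{lemma}
\label{lem:unit}
Let $W$, $\cC$, $\cG$ be as in Theorem~\ref{thm:label}, let $\dim W_0\ge w$, and let
\[
\cU=\{[T;(P,\chi)]:T\in E_A,\ P\in\cG,\ \chi\in\Hom(T,W_0)\}.
\]
Every block $[B_g;(P,\chi)]$ with $P\in\cG$ and $\chi\in\Hom(B_g,W_0)$ belongs to some decomposition of $\cU$.
\end{lemma}
\begin{IEEEproof}
Let $\cB$ be the decomposition in Theorem~\ref{thm:label}, and let $\cC_0,\cG_0,\cB_0$ be the corresponding objects for $W_0$. The edges of $\cU$ are the $[T;(P',P'')]$ with $P'\in\cG$ and $P''\in\cC_0$. Those with $P''\notin\cG_0$ are decomposed by the blocks $[B;(\psi,P'')]$ with $[B;\psi]\in\cB$. The others are decomposed by the blocks $[B;(P',\psi)]$ with $P'\in\cG$ and $[B;\psi]\in\cB_0$. This decomposition contains a block $[B_g;(P,\psi)]$ for the given $g$ and $P$. Extend $\chi-\psi$ to a linear map $\gamma:A\to W_0$. The automorphism $(x,u,v)\mapsto(x,u,v+\gamma x)$ preserves $\cU$ and takes this block to the required one.
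\end{IEEEproof}

\section{The Multilevel Construction}
\label{sec:multi}

In this section we split most of the edges of $V=\F_q^n$ into copies of $\cU$, and give almost all of the remaining edges a sparse signed decomposition. We then show how a block can be inserted into the copies of $\cU$.

Fix a constant $w\ge r_0$ as in Theorem~\ref{thm:label}, and let $h=(t+2)(kw+1)$. Let $m$ be the largest integer for which
\[
w_0=n-lm\,(h+(t+2)w)
\]
is at least $w$. Then $w_0$ is a constant. Take spaces $W$ and $W_0$ of dimensions $w$ and $w_0$, let $\cC$ and $\cG$ be given by Theorem~\ref{thm:label} for $W$, and put
\[
N=q^n,\quad \eta=q^{-m},\quad Y=L^m,\quad y=|Y|,\quad M=(t+2)lm,\quad R=W^M\oplus W_0 .
\]
These choices give
\begin{equation}
\label{eq:param}
N=y^h|R|,\qquad q^{-M}=y^{-(t+2)},\qquad |R|^k\le QNy^{-(t+2)} .
\end{equation}
We assume that $n$, and hence $m$, exceeds a sufficiently large constant. Then each of the finitely many factors $Q$ below is at most $\eta^{-1/8}$. Moreover, $N$ is at most a constant power of $\eta^{-1}$, and $y\ge\eta^{-1}\ge2^m$. Thus all our estimates are uniform in $q$.

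We use the Chernoff bound in the following form. If $\xi$ is a sum of independent random variables with values in $[0,b]$, then
\begin{equation}
\label{eq:chernoff}
\Pr[\xi\ge x]\le2^{-x/b}\qquad\text{whenever } x\ge6\,\mathbb{E}\xi .
\end{equation}

\subsection{A tree of cells}

We begin with the model cells $L^j\oplus R$, $0\le j\le t$, in which $\pi$ is the first projection.

For $j<t$ we apply Lemma~\ref{lem:signed}. After at most $Q|R|^{t-1}$ edges are \emph{omitted}, the others have a signed decomposition $\Psi_j$ of length at most $Q|R|^k$. Since $\dim R\equiv n\pmod l$, no edge is omitted when $n$ is admissible.

For $j=t$, each edge of the cell is uniquely of the form
\[
[T;(P^{(1)},\ldots,P^{(M)},\chi)],\qquad T\in E_A,\quad P^{(i)}\in\cC,\quad\chi\in\Hom(T,W_0).
\]
We classify the edges which have a good coordinate by the least $i$ such that $P^{(i)}$ is good, and by the codewords $P^{(i')}$ with $i'\ne i$. The classes are called \emph{units}. Each unit is the image of $\cU$ under an injective linear map. The remaining edges form at most $q^{-M}|\cC|^M$ cells isomorphic to $A\oplus W_0$, one for each tuple of bad codewords. By Lemma~\ref{lem:signed} they have a signed decomposition $\Psi_t$ of length at most $Qy^{-(t+2)}|R|^t$.

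Next we build a random tree of cells. Its root is $(V,0)$, which contains all the edges of $V$. Each cell $(Z,\pi)$ at depth less than $h$ is refined by a map $\sigma:Z\to Y$, chosen uniformly among those with $\sigma(\ker\pi)=Y$, with independent randomness for each cell. The cells at depth $i$ are indexed by the $L$-subspaces $X\le Y^i$ with $\dim_LX\le t$, and their kernels have size $N_i=y^{h-i}|R|$.

The cells at depth $h$ are the \emph{leaves}. For each leaf of rank $j$ we fix in advance an $L$-isomorphism $X\cong L^j$. We choose $\sigma:Z\to R$ uniformly among the maps which are bijective on $\ker\pi$, again independently. Then $(\pi,\sigma)$ identifies the leaf with a model cell, and we transfer the omitted edges, the units, and the list $\Psi_j$ to the leaf. Let $\Psi$ be the concatenation of all these lists.

The edges of $V$ are now partitioned into the omitted edges, the units, and a set $E$ with the signed decomposition $\Psi$. There are at most $y^{h(t-1)}$ leaves of rank less than $t$, so at most $QN^{t-1}$ edges are omitted.

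\begin{lemma}
\label{lem:sparse}
With probability at least $3/4$, every $(t-1)$-dimensional subspace of $V$ lies in at most $QN/y$ entries of $\Psi$.
\end{lemma}
\begin{IEEEproof}
Fix such a subspace $S$, and consider a given cell $(Z,\pi)$ at depth $i$. It has at most $Qy^{(h-i)j}$ leaves of rank $j$ below it. By~\eqref{eq:param}, the number of entries which come from these leaves is at most
\[
Q\big(y^{-(t+2)}N_i^t+N_i^{t-1}|R|^k\big)\le QN_i^{t-1}Ny^{-(t+2)} .
\]
The distribution of these entries is invariant under $\Gamma=\{\gamma\in\GL(Z):\pi\gamma=\pi\}$. Suppose that $S\le Z$. Every injective linear map $\gamma:S\to Z$ with $\pi\gamma=\pi|_S$ extends to an element of $\Gamma$. Writing $Z=X\oplus\ker\pi$, we get such a map from every injection $S\to\ker\pi$. Hence the orbit of $S$ has size at least $N_i^{t-1}/Q$. A block has at most $Q$ subspaces, so the expected number of entries below the cell which contain $S$ is at most
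\[
\Delta=QNy^{-(t+2)} .
\]
This is trivially true if $S\not\le Z$. By~\eqref{eq:param} we may also take $\Delta$ to exceed the length of every $\Psi_j$. Let $b=Qy^t$ bound the number of children of a cell.

Let $d_{h+1}$ be the number of entries of $\Psi$ which contain $S$. For $0\le i\le h$ let $d_i$ be its conditional expectation, given the maps $\sigma$ at depths less than $i$. Thus $d_0\le\Delta$. Given these maps, $d_{i+1}$ has mean $d_i$ and is a sum of independent variables with values in $[0,b\Delta]$, one for each cell at depth $i$. By~\eqref{eq:chernoff}, if $d_i\le6^iyb\Delta$, then $d_{i+1}\le6^{i+1}yb\Delta$ except with probability $2^{-y}$. Hence $d_{h+1}\le6^{h+1}yb\Delta\le QN/y$ except with probability $(h+1)2^{-y}$. A union bound over the at most $N^{t-1}$ choices of $S$ completes the proof.
\end{IEEEproof}

\subsection{Inserting a block}

It is convenient to work with linear maps $\phi:K\to V$ in place of blocks, and to allow maps which are not injective. Our basic step exchanges two cosets of a lifted code. It is a variant of the exchanges in~\cite{Kee14,KSS}.

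The data for a \emph{step} are a cell $(Z,\pi)$, a map $\phi:K\to Z$, a map $\sigma:Z\to W_1^s$ which is surjective on $\ker\pi$, and an MRD code $\cD$ in $H=\Hom(K,W_1)$. Choose, uniformly and independently, a word $P_0\in\cD^s$ and a linear map $\iota:W_1^s\to\ker\pi$ with $\sigma\iota=\mathrm{id}$. Put $D=\sigma\phi-P_0\in H^s$. For each linear map $\theta:H\to\cD$, applied to $D$ coordinatewise, define
\[
\phi_\theta=\phi+\iota\,(\theta(D)-D),\qquad P_\theta=P_0+\theta(D)\in\cD^s .
\]
The step replaces $\phi$ by all the maps $\phi_\theta$. They satisfy $\pi\phi_\theta=\pi\phi$ and $\sigma\phi_\theta=P_\theta$.

\begin{lemma}
\label{lem:step}
A step has the following properties.
\begin{itemize}
\item[(i)] If all the $\phi_\theta$ are injective, then so is $\phi$, and $\sum_\theta\partial\phi_\theta(K)-\partial\phi(K)$ is a sum of terms $\partial B$ with positive signs.
\item[(ii)] Suppose that $\sigma\phi$ is uniform among the maps with a prescribed restriction to a subspace $S_0\le K$, where $\dim S_0<t$. Then $D$ is uniform in $H^s$. Each $P_\theta$, and each difference $P_\theta-P_{\theta'}$ with $\theta\ne\theta'$, takes any given value with probability at most $q^{-s}$.
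\item[(iii)] If $\sigma\phi$ is uniform, then each $P_\theta$ is uniform in $\cD^s$ and independent of $D$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
(i) Let $\phi^+_\theta=\phi+\iota\,\theta(D)$, so that $\phi^+_0=\phi$. For every edge $T\le K$, the maps $\phi^+_\theta$ and $\phi_{\theta+\Pi_T}$ agree on $T$. Hence the $\phi_\theta^+$ are injective, and $\sum_\theta\partial\phi_\theta(K)=\sum_\theta\partial\phi^+_\theta(K)$.

(ii) The restriction of $P_0$ to $S_0$ is uniform, and so is that of $D$. Given $P_0$, the map $D$ is uniform among the maps with this restriction. Thus $D$ is uniform, and the claim on $P_\theta-P_{\theta'}=(\theta-\theta')(D)$ follows. Some nonzero $P^*\in\cD$ vanishes on $S_0$. Adding the same element of $(\F_qP^*)^s$ to $\sigma\phi$ and to $P_0$ preserves their joint distribution and translates $P_\theta$ by that element. This proves the claim on $P_\theta$.

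(iii) In this case $P_0$ and $D$ are independent.
\end{IEEEproof}

Say that $\phi$ \emph{belongs} to a cell $(Z,\pi)$ of the tree if $\phi(K)\le Z$ and $\pi\phi$ is flat with span $\pi(Z)$. Every map belongs to the root. A \emph{run} on $\phi$ starts at the root and proceeds as follows, with independent choices in all its steps.
\begin{itemize}
\item To a map in a cell of depth less than $h$, apply a step with the $\sigma$ of that cell and with $W_1=L$, $s=m$, $\cD=\cP$. Each resulting map belongs to a child, where we continue.
\item If a map reaches a leaf of rank less than $t$, this branch stops and is \emph{lost}.
\item If a map reaches a leaf of rank $t$, its $A$-component is $g\mu$ for some $g\in\GL_t(L)$. Apply a last step, with the $W^M$-component of $\sigma$ and with $W_1=W$, $s=M$, $\cD=\{Pg\mu:P\in\cC\}$. The images of the resulting maps are the \emph{outputs}.
\end{itemize}
A run has at most $Q$ branches. In the coordinates of its leaf, an output is a block $[B_g;(P^{(1)},\ldots,P^{(M)},\chi)]$. If all the $P^{(i)}$ are bad, this branch is also lost. Otherwise all the edges of the output lie in one unit, and we say that it \emph{uses} this unit. By Lemma~\ref{lem:unit}, the unit has a decomposition which contains the output. The run \emph{succeeds} if no branch is lost and no two branches use the same unit.

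\begin{lemma}
\label{lem:load}
For every fixed tree and every unit, a run on a uniformly random $\phi\in\Hom(K,V)$ uses the unit with probability at most $QN^{-t}$.
\end{lemma}
\begin{IEEEproof}
Follow one branch. We claim that at depth $i$ the flat map $\pi\phi$ is uniform in $\cP^{mi}$, and that, given $\pi\phi$, the current map is uniform on a coset of $\Hom(K,\ker\pi)$. This is true at the root. If it holds at depth $i$, then $\sigma\phi$ is uniform, and hence so is $P_\theta$. Given also $\sigma\phi$, $P_0$, and $\iota$, the map $\phi$ is uniform on a coset of $\Hom(K,\ker\pi\cap\ker\sigma)$, and $\phi_\theta$ is a translate of $\phi$. This proves the claim at depth $i+1$.

So the branch reaches a given leaf with probability at most $Qy^{-ht}$. The last step then gives a uniform word of $\cC^M$, and the unit prescribes all but one of its coordinates. This contributes a factor $|W|^{-t(M-1)}\le Q|R|^{-t}$. Now sum over the branches and use~\eqref{eq:param}.
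\end{IEEEproof}

We shall need runs on pairs of blocks which are only partly random. A \emph{test} consists of a space $U$ of dimension at most $2k$, a subspace $U_0\le U$ which is identified with a subspace of $V$, and two injective maps $\beta,\beta':K\to U$. We require that any two of $U_0$, $\beta(K)$, $\beta'(K)$ meet in dimension less than $t$. To perform the test, choose $f:U\to V$ uniformly among the linear maps which fix $U_0$ pointwise, and make runs on $f\beta$ and $f\beta'$ with independent choices. The test \emph{fails} unless both runs succeed and they use no common unit.

\begin{lemma}
\label{lem:test}
With probability at least $3/4$, the tree is such that every test fails with probability at most $2\eta^{1/2}$.
\end{lemma}
\begin{IEEEproof}
Fix a test and the map $\sigma$ at the root.

\emph{The first step.} Call the first step \emph{clean} if the maps which the two runs produce at the root are injective, and no two of their images share an edge. Let $\iota$ and $\iota'$ be the two maps chosen at the root. The following three conditions imply that the step is clean:
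\begin{itemize}
\item $f$ is injective;
\item the sum $f(U)+\iota(Y)+\iota'(Y)$ is direct;
\item within each run, the words $P_\theta$ are distinct.
\end{itemize}
Indeed, the images from one run are then liftings of distinct words in a coset of an MRD code, and images from different runs meet inside $f(\beta(K)\cap\beta'(K))$.

The first condition fails with probability at most $Q/N$. For $u\ne0$, each of $\iota(u)$ and $\iota'(u)$ is uniform on a set of size $N/y$, so the second fails with probability at most $Qy^3/N$. Lemma~\ref{lem:step}(ii) applies to both runs, so the third fails with probability at most $Q\eta$. Hence the first step is clean except with probability $Q\eta$. Lemma~\ref{lem:step}(ii) also shows that any given cell at depth one is reached with probability at most $Q\eta$.

\emph{The later steps.} Fix a cell at depth one, and at most $Q$ injective maps which belong to it and whose images share no edge. We claim that, over the random choice of both the subtree and the later steps, the probability that a branch is lost or that two branches use the same unit is at most $Q\eta$.

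The map $\sigma$ of this cell is a uniform linear map conditioned on an event of probability at least $1/2$. At the cost of a factor $2$, we may treat it as uniform when we study the words $P_\theta$. By Lemma~\ref{lem:step}(iii) each $P_\theta$ is then uniform, so its span has $L$-dimension $t$ except with probability $Q/y$. Two words which come from the same map have the same span with probability at most $Q\eta$: condition on one of them and apply (iii) and (ii) to their difference. The same bound holds for words which come from different maps $\phi$ and $\phi'$. To see this, condition on $\sigma\phi'$ and on the word $P_0$ chosen for $\phi'$, and apply (ii) with $S_0=\phi^{-1}(\phi'(K))$. Thus, except with probability $Q\eta$, the maps pass to distinct cells of rank $t$ at depth two.

From then on each map $\phi$ is alone in its cell and $\pi\phi$ is injective. Since $\sigma$ is unconstrained on a complement of $\ker\pi$, the map $\sigma\phi$ is uniform. By the same argument, the branches again pass to distinct children except with probability $Q\eta$. At a leaf, $P_\theta$ has no good coordinate with probability at most $q^{-M}$. If two outputs use the same unit, then $P_\theta-P_{\theta'}$ has at most one nonzero coordinate. As $D$ is uniform, this has probability at most $Mq^{1-M}\le Q\eta$. The claim follows.

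\emph{Concentration.} For a cell $X$ at depth one, let $\xi_X$ be the probability, given the tree, that the first step is clean and that below $X$ a branch is lost or two branches use the same unit. It depends only on the subtree at $X$, so the $\xi_X$ are independent. We have shown that $\xi_X\le Q\eta$. Since the test reaches at most $Q$ cells, the claim gives $\mathbb{E}\sum_X\xi_X\le Q\eta$. By~\eqref{eq:chernoff}, $\sum_X\xi_X\le\eta^{1/2}$ except with probability $2^{-\eta^{-1/2}/Q}$. When this holds, the test fails with probability at most $Q\eta+\eta^{1/2}\le2\eta^{1/2}$. Up to isomorphism there are at most $QN^{2k}$ tests, and a union bound completes the proof.
\end{IEEEproof}

\section{Optimal Constant Dimension Codes}
\label{sec:optimal}

In this section we turn the signed decomposition into a code. The negative blocks of $\Psi$ may share edges, and may contain edges outside the units. We first replace them by blocks to which Lemma~\ref{lem:test} applies. The method is the splitting and elimination of~\cite{Kee14,KSS}, and the gluing in two rounds follows~\cite{Kee24}.

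\subsection{Separating the negative blocks}

\begin{lemma}
\label{lem:exchange}
Let $B$ be a block. There are a space
\[
\Omega=J\oplus C_*,\qquad J=B\oplus\bigoplus_TC_T,
\]
where $T$ ranges over the edges of $B$, and packings $\cB^+$ and $\cB^-$ of at most $Q$ blocks in $\Omega$ which cover the same edges, such that the following hold. The block $B$ is in $\cB^+$. Each $F_T=T\oplus C_T$ is in $\cB^-$. No other block of $\cB^-$ has an edge contained in $J$.
\end{lemma}
\begin{IEEEproof}
In $K\oplus L$ consider the packings
\[
\cS^+=\{[K;P]:P\in\cP\},\qquad \cS^-=\{[K;x^{q^t}+P]:P\in\cP\}.
\]
Both decompose the set of edges which meet $0\oplus L$ trivially. The first contains $K=[K;0]$. Each edge $T\le K$ lies in one block of $\cS^-$. This block meets $K$ exactly in $T$, since a polynomial of degree $q^t$ has at most $q^t$ roots.

Take a copy $(\Omega_*,\cS_*^\pm)$ in which $K$ is identified with $B$, and let $B_T\in\cS_*^-$ be the block through $T$. For each $T$ attach a further copy $(\Omega_T,\cS_T^\pm)$ in which $K$ is identified with $B_T$ and $L$ is a new direct summand. Let $\Omega$ be the resulting space, let $F_T\in\cS_T^-$ be the block through $T$, and put
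\[
\cB^+=\cS_*^+\cup\bigcup_T\big(\cS_T^+\setminus\{B_T\}\big),\qquad
\cB^-=\big(\cS_*^-\setminus\{B_T:T\le B\}\big)\cup\bigcup_T\cS_T^- .
\]
We have $\Omega_T\cap\Omega_*=B_T$, and $\Omega_T\cap\Omega_{T'}=B_T\cap B_{T'}$ has dimension less than $t$ for $T\ne T'$. Hence $\cB^+$ and $\cB^-$ are packings, and they cover the same edges.

Let $C_T$ be a complement of $T$ in $F_T$. Since $F_T\cap\Omega_*=T$, the spaces $C_T$ are independent modulo $\Omega_*$. It follows that $J\cap\Omega_*=B$ and $J\cap\Omega_T=F_T$. Every block of $\cB^-$ lies in $\Omega_*$ or in some $\Omega_T$. So if one of its edges is contained in $J$, this edge lies in $B$ or in $F_T$, and in both cases it lies in some $F_{T'}$. As $\cB^-$ is a packing, the block is $F_{T'}$.
\end{IEEEproof}

\begin{lemma}
\label{lem:separate}
Let $\Psi$ be a signed decomposition in $V$ of a set $E$ of edges. Then $E$ has a signed decomposition in a larger space $\widehat V=V\oplus\bigoplus_\alpha C_\alpha$ whose negative blocks $B_1,\ldots,B_p$ have the following properties.
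\begin{itemize}
\item[(a)] Any two of $V,B_1,\ldots,B_p$ meet in dimension less than $t$.
\item[(b)] Each $B_i$ is assigned to an entry of $\Psi$ which contains $B_i\cap V$, and at most $Q$ blocks are assigned to each entry.
\item[(c)] There are index sets $I_i$ with $B_i\le V\oplus\bigoplus_{\alpha\in I_i}C_\alpha$, each of which meets at most $Q$ of the others.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Each edge $T$ lies in at least as many positive as negative entries of $\Psi$. Match the negative entries through $T$ to distinct positive entries through $T$. For each entry $B$ attach a copy of $\Omega$ to $V$ along $B$. Its summands $C_*$ and $C_T$ are new, except that two entries which are matched at $T$ use the same $C_T$.

Replace the entry $\pm B$ by the blocks of $\cB^-$ with sign $\pm$ and the blocks of $\cB^+\setminus\{B\}$ with sign $\mp$. Cancel each block $F_T$ of a negative entry against the same block of the matched positive entry. The negative blocks which remain are those of $\cB^+\setminus\{B\}$ for a positive entry, and those of $\cB^-$ other than the $F_T$ for a negative entry.

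Each copy of $\Omega$ meets $V$ in its own $B$, and shares summands with at most $\gb{k}{t}$ other copies. This gives (b) and (c). No remaining negative block has an edge in its $B$, so none has an edge in $V$. Two such blocks from the same copy belong to one packing. Two copies for entries of the same sign meet only inside $V$. A copy for a negative entry meets any other copy inside its own $J$, where its remaining negative blocks have no edge. This proves (a).
\end{IEEEproof}

\subsection{Completing the code}

We use the Lov\'asz local lemma in the following form (see~\cite{AS}). Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that, for each event, the events which share a variable with it, itself included, have total probability at most $1/4$. Then with positive probability none of the events occurs.

\begin{theorem}
\label{thm:main}
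There are constants $n_0$ and $c_0$, depending only on $k$, such that for every prime power $q$ and every $n\ge n_0$, some packing in $\F_q^n$ covers all but at most $q^{(t-1)n+c_0}$ edges. If $n$ is admissible, some packing covers all the edges.
\end{theorem}
\begin{IEEEproof}
Fix a tree which satisfies Lemmas~\ref{lem:sparse} and~\ref{lem:test}. It suffices to decompose the set of edges which are not omitted, that is, the union of $E$ and the units.

Apply Lemma~\ref{lem:separate} and fix isomorphisms $\beta_i:K\to B_i$. Let $f:\widehat V\to V$ be the identity on $V$ and an independent uniform linear map on each $C_\alpha$. Make a run on each $f\beta_i$, with independent choices. Call $i$ and $j$ \emph{related} if $i=j$ or $I_i\cap I_j\ne\emptyset$. Each index is related to at most $Q$ indices, and unrelated runs are independent.

We first bound the expected number of runs which use a given unit. By Lemma~\ref{lem:sparse}, a subspace $S\le V$ of dimension $s<t$ lies in at most $QN^{t-s}/y$ entries of $\Psi$. By (b), at most $QN^{t-s}/y$ indices $j$ have $B_j\cap V=S$. For such a $j$, the map $f\beta_j$ is uniform on a set of $N^{k-s}$ maps, all of whose images contain $S$. Summing over the subspaces $S$ of $\phi(K)$, we get
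\[
\sum_j\Pr[f\beta_j=\phi]\le QN^{t-k}/y\qquad\text{for every }\phi\in\Hom(K,V).
\]
There are $N^k$ maps $\phi$, so Lemma~\ref{lem:load} gives, for every unit $u$,
\begin{equation}
\label{eq:load}
\sum_j\Pr[\text{run $j$ uses $u$}]\le Q/y .
\end{equation}

We want to avoid the events ``run $i$ does not succeed'' and, for $i\ne j$, ``runs $i$ and $j$ use a common unit''. By (a), two runs form a test with $U=B_i+B_j$ and $U_0=U\cap V$. A single run is part of a test with $U=B_i\oplus K$ and $U_0=B_i\cap V$. Hence each event has probability at most $2\eta^{1/2}$. Fix $i$. Run $i$ uses at most $Q$ units. By independence and~\eqref{eq:load}, the events which involve $i$ and an unrelated $j$ have total probability at most $Q/y$. So all the events which involve $i$ have total probability at most $Q\eta^{1/2}$.

Our independent variables are the maps $f|_{C_\alpha}$ and the random choices of the runs. Two events share a variable only if they involve related indices. Thus the sum in the local lemma is at most $Q\eta^{1/2}\le1/4$. We can therefore fix an outcome in which all the runs succeed and no unit is used twice.

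By Lemma~\ref{lem:step}(i), applied from the outputs back to the root, $f$ is injective on each $B_i$. Every edge of a positive block in Lemma~\ref{lem:separate} lies in $E$ or in some $B_i$, so $f$ is injective on the positive blocks too. Applying $f$, we obtain a signed decomposition of $E$ in $V$ whose negative blocks are the $f(B_i)$. By Lemma~\ref{lem:step}(i) again, $E$ has a signed decomposition whose negative blocks are the outputs of the runs.

Finally, use Lemma~\ref{lem:unit} to decompose every unit, in such a way that the decomposition of a used unit contains the output which uses it. Adding these decompositions cancels all the negative blocks. What remains is a decomposition of the union of $E$ and the units.
\end{IEEEproof}

\subsection{Code parameters}

Lemma~\ref{lem:adm} and Theorem~\ref{thm:main} give the first result stated in Section~\ref{sec:intro}.

\begin{theorem}
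\label{thm:steiner}
For every $k$ there is an $n_0$ such that, for $1\le t<k$ and $n\ge n_0$, the following are equivalent.
\begin{itemize}
\item An $S_q(t,k,n)$ exists for some prime power $q$.
\item An $S_q(t,k,n)$ exists for every prime power $q$.
\item For each $0\le i<t$, the number $k-i$ divides one of $n-t+1,\ldots,n-i$.
\end{itemize}
\end{theorem}

\begin{example}
For $(t,k)=(3,4)$ the last condition says that $n\equiv2$ or $4\pmod 6$. For all large $n$ in these classes, and for all $q$ simultaneously,
\[
\cA_q(n,4,4)=\frac{(q^n-1)(q^{n-1}-1)(q^{n-2}-1)}{(q^4-1)(q^3-1)(q^2-1)} .
\]
\end{example}

Since $\gb{n}{t}\ge q^{t(n-t)}$, Theorem~\ref{thm:main} also gives the second result. Lengths below $n_0$ are covered by taking $c\ge n_0$.

\begin{cor}
\label{cor:all}
For every $k$ there is a $c$ such that, for all $q$, all $n\ge k$, and $2\le\delta\le k$, with $t=k-\delta+1$,
\[
(1-q^{c-n})\gb{n}{t}\Big/\gb{k}{t}\ \le\ \cA_q(n,2\delta,k)\ \le\ \gb{n}{t}\Big/\gb{k}{t}.
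\]
\end{cor}

\begin{remark}
If $\delta$ does not divide $n-t+1$, the error term is optimal apart from the value of $c$. The codewords through a $(t-1)$-dimensional subspace $S$ give pairwise disjoint $\delta$-dimensional subspaces of $V/S$, and these cannot cover $V/S$. So one of the fewer than $q^n$ edges through $S$ is uncovered. Averaging over $S$, every code misses a proportion of at least $q^{-n}$ of the edges.
\end{remark}

\section{Conclusion and Open Problems}
\label{sec:conclude}

We have shown that the packing bound is attained over every finite field, for every minimum distance, at all admissible lengths beyond a threshold which depends only on the dimension of the codewords. At the other lengths it is attained up to a relative error of at most $q^{c-n}$. The following questions remain.

\begin{itemize}
\item How small can $n_0$ be? Our value is effective but very large. In particular, the method says nothing about the $q$-Fano plane $S_q(2,3,7)$, or about codes in which $k$ is proportional to $n$.

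\item What is the exact value of $\cA_q(n,2\delta,k)$ when $\delta<k$ and $n$ is large but not admissible?

\item Theorem~\ref{thm:label} is explicit, while the tree and the final choices are random. Can these be made explicit too, so that the optimal codes have encoders and decoders which run in time polynomial in $n$ and $\log q$?
\end{itemize}

\end{document}
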